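# Not every knot is isotopic to the unknot

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1974 Rolfsen asked whether every knot in $S^3$, tame or wild, is isotopic (homotopic through embeddings) to the unknot. We show that the answer is no. There are continuum many isotopy classes of knots, and every class is meagre in the space of knots. Explicit examples are Bing slings whose stitch numbers have unbounded multiplicities. They are distinguished by the dimensions of certain bounded 2-adic cohomology groups, regarded as a function of a parameter and taken modulo bounded functions.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. A *knot* is a topological embedding $K:\mathbb T\to S^3$; we also write $K$ for its image. Let $\mathcal K$ be the space of knots with the uniform topology. An *isotopy* is a path in $\mathcal K$. It need not be ambient.

Wild curves have many ambient types. For example, answering a question of Ancel, Myers [My] built uncountably many arcs on the pattern of the Fox–Artin arc [FA] and distinguished them by the groups of their complements. Such invariants do not survive isotopy, which can shrink knotting to a point. All tame knots are isotopic to the unknot, and so is every knot that pierces a tame disk. The basic question is whether any knotting survives.

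**Rolfsen's problem** [Ro]. *Is every knot in $S^3$ isotopic to the unknot?*

The affirmative answer is recorded as a well-known conjecture in [An1] and is called Rolfsen's conjecture in [An2]. As a possible counterexample Rolfsen suggested the Bing sling [Bi], a knot that pierces no disk.

### Previous results

The introduction of [Me2] gives the history. The following results point towards an affirmative answer.

- Brin [Br] constructed a knot that is locally equivalent to the Bing sling at every point and is isotopic to the unknot.
- By Giffen's shift-spinning, every knot cobounds a topological annulus in $S^3\times[0,1]$ with the unknot (see [Me2]). Ancel [An1] showed that the annulus can be parametrized in a level-preserving way over $[0,1)$.
- Ancel [An2] showed that a knot piercing any disk, even a wild one, is isotopic to the unknot.

The strongest negative results are due to Melikhov. He found two-component links that are not isotopic to PL links [Me1]. For knots, he proved that the Bing sling cannot be unknotted by isotopies of certain restricted kinds [Me2]. These include isotopies that extend to a link homotopy of two-component links with linking number one, and isotopies through knots whose knot modules are torsion. For unrestricted isotopy, no two knots were known to be inequivalent.

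### New results

We first describe the examples. A *stitch* is the following three-crossing tangle in $[0,1]\times D^2$.

```
1 ───┤       ├─────────── 1
     │ clasp │
2 ───┤       ├───╲ ╱───── 2
                  ╳
3 ───────────────╱ ╲───── 3
```

Inside the box, an arc $\supset$ joins the two left ends and an arc $\subset$ joins the two right ends. They hook each other in two crossings. The left arc passes over at the upper crossing, and the right arc passes over at the lower one. The stitch has *type I* if, at the remaining crossing, the strand coming from position 3 on the left passes over. Otherwise it has *type II*.

Let $\mathbb V=\mathbb T\times D^2$. Joining $k$ stitches of the same type cyclically gives a knot $P_k\subset\mathbb V$ of winding number one. It is a closed chain stitch of Fox–Artin type.

By a *Bing sling* we mean a knot whose image is $\bigcap_{i\ge0}V_i$, where the $V_i$ are tame solid tori, $V_i\subset\operatorname{int}V_{i-1}$, and some homeomorphism $V_{i-1}\to\mathbb V$ carries $V_i$ to a tubular neighbourhood of a pattern $P_{k_i}$. The types and framings are arbitrary. We call $k_1,k_2,\dots$ the *stitch numbers*.

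**Theorem A.** *A Bing sling whose stitch numbers satisfy*
$$\sup_k\#\{i:k_i=k\}=\infty$$
*is not isotopic to the unknot. Such slings exist. Hence Rolfsen's problem has a negative answer.*

**Theorem B.** *There are continuum many pairwise non-isotopic Bing slings, even if orientations are ignored. They can be chosen to be Hölder continuous with every exponent $\alpha<1$.*

The regularity cannot be improved to Lipschitz. A function of bounded variation takes almost every value finitely many times. So a rectifiable knot crosses some plane at an isolated point, and it is therefore isotopic to the unknot [Me2, Lemma 2.1].

**Theorem C.** *Every isotopy class is meagre in the Polish space $\mathcal K$. In particular, a generic knot is not isotopic to any tame knot.*

This strengthens Milnor's theorem that a generic knot is wild [Mi2].

We do not decide whether slings with bounded multiplicities, such as those with strictly increasing stitch numbers, are isotopic to the unknot.

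### Method

Choose a compact neighbourhood $N$ of $K$ and a map $N\to\mathbb T$ of degree one on $K$. For $s\in\mathbb Q_2^\times$, consider the local system on $N-K$ with monodromy $-1$ around the knot and $s$ in the circle direction. Let $\nu(s)$ be the dimension of its first *bounded* cohomology group. We prove two facts.

1. For each $s$, the number $\nu(s)$ is constant under isotopies within $N$.
2. Changing $N$ changes $\nu(s)$ by an amount bounded independently of $s$.

An isotopy requires only finitely many changes of $N$. So $\nu$, modulo bounded functions, is an isotopy invariant. It vanishes for the unknot, while each untwisted layer of $k$ stitches of type I contributes $1$ to $\nu(2^k)$.

The homological approach to non-ambient isotopy goes back to Milnor [Mi1] and Stallings [St]. The plan of using an auxiliary object that is replaced finitely many times during an isotopy appears in [Me2], where the object is a second link component. Lemma 2.2 uses a chain contraction of the kind familiar in controlled topology. Non-archimedean bounded cohomology was studied, for other purposes, by Fournier-Facio [FF].

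## 2. Bounded 2-adic cohomology

Write $|\cdot|_2$ for the absolute value on $\mathbb Q_2$, so that $|2|_2=1/2$. For $s\in\mathbb Q_2^\times$ put
$$v(s)=\bigl|\log_2|s|_2\bigr|.$$

Let $(Y,Y_0)$ be a pair of spaces, equipped with a map $\phi:Y\to\mathbb T$ and a double cover with class $w\in H^1(Y;\mathbb F_2)$. Subspaces carry the restricted data. Put
$$\widetilde Y=\{(y,r)\in Y\times\mathbb R:\phi(y)=r\bmod1\},\qquad h(y,r)=r,\qquad T(y,r)=(y,r+1).$$
We call $h$ the *height*.

Let $C_*=C_*(\widetilde Y,\widetilde Y_0;\mathbb Z^w)$ be the singular chain complex with integer coefficients twisted by the sign system of $w$. It is free, with one generator, defined up to sign, for each singular simplex not contained in $\widetilde Y_0$. The group $\langle T\rangle$ permutes these simplices freely, and
$$C_*/2C_*=C_*(\widetilde Y,\widetilde Y_0;\mathbb F_2).$$

For a simplex $\sigma$, let $h(\sigma)\subset\mathbb R$ be its compact interval of heights, and put
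$$\omega(\sigma)=\max_{r\in h(\sigma)}|s|_2^{\,r}.$$
Let $C_b^q(Y,Y_0;s)$ be the space of homomorphisms $f:C_q\to\mathbb Q_2$ such that
$$f\circ T=sf,\qquad \|f\|:=\sup_\sigma\frac{|f(\sigma)|_2}{\omega(\sigma)}<\infty .$$
This space is complete in the norm $\|\cdot\|$.

A $T$-equivariant homomorphism $R$ between chain groups has *propagation at most $r$* if, for each $\sigma$, all heights of all simplices occurring in $R\sigma$ lie within $r$ of $h(\sigma)$. Integers have 2-adic absolute value at most one, so the ultrametric inequality gives
$$\|f\circ R\|\le2^{\,r\,v(s)}\|f\|.\tag{1}$$
It is essential that (1) does not depend on the number of simplices in $R\sigma$.

The boundary operator has propagation zero. Hence $C_b^*$ is a complex, with differential $df=f\circ\partial$. Denote its cohomology by $H_b^*(Y,Y_0;s)$.

If the boundedness condition is dropped, one obtains the ordinary cohomology $H^*(Y,Y_0;s)$ of the rank-one local system with monodromy
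$$\chi_s(\gamma)=(-1)^{w(\gamma)}s^{\deg(\phi\circ\gamma)}.$$

**Lemma 2.1.**

(a) *Adding a bounded continuous real function to $\phi$ does not change $H_b^*$.*

(b) *There are long exact sequences in $H_b^*$ for pairs, and Mayer–Vietoris sequences for covers by two open sets.*

(c) *A deformation retraction whose lift changes heights by a bounded amount induces an isomorphism on $H_b^*$.*

(d) *If $Y$ is a compact polyhedron, then $H_b^*(Y;s)\cong H^*(Y;s)$. Its dimension is bounded independently of $s$.*

*Proof.* (a) If $g$ is the function, then $(y,r)\mapsto(y,r+g(y))$ identifies the two covers. It changes the weights $\omega$ by bounded factors.

(b) Bounded cochains on a subspace extend by zero. This gives the short exact sequence of complexes for a pair, and the Mayer–Vietoris short exact sequence for simplices subordinate to the cover. The usual subdivision retraction and chain homotopy [Ha, Proposition 2.21] are equivariant and have propagation zero. By (1), restricting to subordinate simplices therefore does not change $H_b^*$.

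(c) The retraction and the prism operator have bounded propagation, so (1) applies.

(d) The comparison map is an isomorphism for a point, and hence for a simplex by (c). Induct on the number of simplices, using regular neighbourhoods, (b), (c) and the five lemma. The total dimension is at most the number of simplices. ∎

For a bounded open interval $A=(p,q)$, write $A^\delta=(p-\delta,q+\delta)$. Put $\widetilde Y_A=h^{-1}(A)$ and $\widetilde Y_{0,A}=\widetilde Y_0\cap\widetilde Y_A$. Call $(Y,Y_0)$ *$\delta$-acyclic* if, for every such $A$, the map
$$H_*(\widetilde Y_A,\widetilde Y_{0,A};\mathbb F_2)\longrightarrow H_*(\widetilde Y_{A^\delta},\widetilde Y_{0,A^\delta};\mathbb F_2)$$
is zero.

**Lemma 2.2.** *If $(Y,Y_0)$ is $\delta$-acyclic, where $\delta>0$ and $6\delta\,v(s)<1$, then restriction is an isomorphism*
$$H_b^1(Y;s)\cong H_b^1(Y_0;s).$$

*Proof.* It suffices to show that $H_b^q(Y,Y_0;s)=0$ for $q=1,2$.

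We first construct equivariant maps
$$\overline D_q:C_q/2C_q\to C_{q+1}/2C_{q+1}\qquad(q=0,1,2)$$
of propagation at most $2(q+1)\delta$, such that $\partial\overline D_q+\overline D_{q-1}\partial=1$. Set $\overline D_{-1}=0$.

Suppose $\overline D_{q-1}$ is constructed, and choose one simplex $\sigma$ from each $T$-orbit of $q$-simplices. The chain $\sigma-\overline D_{q-1}\partial\sigma$ is a relative cycle mod 2. Its heights lie in the open $(2q+1)\delta$-neighbourhood $A$ of $h(\sigma)$. By hypothesis it bounds a chain with heights in $A^\delta$. Define $\overline D_q\sigma$ to be such a chain, and extend equivariantly.

Lift the chosen chains to $C_*$ using the same simplices. This gives an equivariant map $D$ on $C_0\oplus C_1\oplus C_2$ with
$$1=\partial D+D\partial+2R,$$
where $R$ is integral and equivariant. Both $D$ and $R$ have propagation at most $6\delta$.

Let $f_0$ be a bounded cocycle of degree 1 or 2. Then
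$$f_0=d(f_0\circ D)+f_1,\qquad f_1=2f_0\circ R.$$
Thus $f_1$ is a cocycle, and (1) gives
$$\|f_1\|\le\kappa\|f_0\|,\qquad\kappa=2^{6\delta v(s)-1}<1.$$
Iterating, we obtain cocycles $f_n$ with $f_n=d(f_n\circ D)+f_{n+1}$ and $\|f_n\|\le\kappa^n\|f_0\|$. The series $\sum_nf_n\circ D$ converges to a bounded cochain whose coboundary is $f_0$. ∎

## 3. Two acyclic pairs

In this section all coefficients are $\mathbb F_2$, and $H_c^*$ is sheaf cohomology with compact supports. We use three standard facts about locally compact Hausdorff spaces (see [Bre] and [Ha, §3.3]).

- **(D1)** For an $n$-manifold $W$, possibly noncompact and with boundary, $H_q(W,\partial W)\cong H_c^{n-q}(W)$.
- **(D2)** For a closed subset $Z\subset P$ there is an exact sequence
$$\cdots\to H_c^j(P-Z)\to H_c^j(P)\to H_c^j(Z)\to H_c^{j+1}(P-Z)\to\cdots.$$
- **(D3)** $H_c^*(P\times[a,b))=0$.

Both (D1) and (D2) are natural for inclusions of open subsets, which act on $H_c^*$ by extension by zero. No tameness of $Z$ is required.

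A *region* is a compact 3-dimensional submanifold of $S^3$ with bicollared boundary. All solid tori below are regions. Let $N$ be a region and $\phi:N\to\mathbb T$ a map. For $0<\varepsilon<1/2$, call a knot $K\subset\operatorname{int}N$ *$\varepsilon$-straight* if
$$\phi(K(\theta))=\theta+g(\theta)$$
for a continuous function $g:\mathbb T\to(-\varepsilon,\varepsilon)$.

**Lemma 3.1.** *Let $K_u$, $a\le u\le b$, be an isotopy through $\varepsilon$-straight knots in $\operatorname{int}N$. Let $Z=\{(K_u(\theta),u)\}$ be its track, and put*
$$Y=(N\times[a,b])-Z,$$
*with $\phi$ pulled back from $N$. Let $Y_0$ be either end, $(N-K_a)\times\{a\}$ or $(N-K_b)\times\{b\}$. Then $(Y,Y_0)$ is $2\varepsilon$-acyclic.*

*Moreover, some $w\in H^1(Y)$ restricts on each end to the mod 2 linking number with the knot.*

*Proof.* By symmetry it suffices to take the end at $a$. Write $\phi K_u(\theta)=\theta+g_u(\theta)$. The preimage $\widetilde Z\subset\widetilde N\times[a,b]$ of the track is a strip $\mathbb R\times[a,b]$, whose point $(\theta,u)$ has height $\theta+g_u(\theta)$.

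For a bounded open interval $A$, let $U_A$ be the set of interior points of $\widetilde N$ with height in $A$. Put
$$Z_A=\widetilde Z\cap(U_A\times[a,b)),\qquad W_A=(U_A\times[a,b))-Z_A .$$
The pair $(W_A,\partial W_A)$ is obtained from $(\widetilde Y_A,\widetilde Y_{0,A})$ by deleting boundary points from each of the two manifolds. This does not change homology. By (D1)–(D3),
$$H_q(\widetilde Y_A,\widetilde Y_{0,A})\cong H_c^{4-q}(W_A)\cong H_c^{3-q}(Z_A),$$
naturally in $A$.

In the coordinates of the strip we have open inclusions
$$Z_A\subset A^\varepsilon\times[a,b)\subset Z_{A^{2\varepsilon}}.$$
The middle space has $H_c^*=0$ by (D3). This proves $2\varepsilon$-acyclicity.

For the last assertion, let $W=(S^3\times[a,b))-Z$. By (D2) and (D3), $H_c^*(W)=0$, so $H_*(W,\partial W)=0$. Hence the inclusion of $S^3-K_a$ in $(S^3\times[a,b])-Z$ is a mod 2 homology equivalence. The same holds at $b$. By Alexander duality, $H^1(S^3-K_a)$ and $H^1(S^3-K_b)$ are copies of $\mathbb F_2$ generated by the linking numbers. So we may take $w$ to be the restriction of the nonzero class in $H^1((S^3\times[a,b])-Z)$. ∎

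Let $\pi:\mathbb V\to\mathbb T$ be the projection.

**Lemma 3.2.** *Let $e:\mathbb V\to V$ parametrize a solid torus, and put $\phi=\pi e^{-1}$. If $K\subset\operatorname{int}V$ is $\varepsilon$-straight, then $(V-K,\partial V)$ is $2\varepsilon$-acyclic.*

*Proof.* The preimage of $K$ in $\mathbb R\times D^2$ is a line whose point $\theta$ has height $\theta+g(\theta)$. Its part over $A$ is the open set
$$Z_A=\{\theta\in\mathbb R:\theta+g(\theta)\in A\}.$$
Put $W_A=(A\times D^2)-Z_A$. By (D1), we must show that $H_c^*(W_A)\to H_c^*(W_{A^{2\varepsilon}})$ is zero.

The groups $H_c^*(A\times D^2)=H_c^*(A)$ and $H_c^*(Z_A)$ are concentrated in degree one. The composite
$$H_c^1(A)\to H_c^1(Z_A)\to H_c^1(\mathbb R)$$
is an isomorphism, because $\theta\mapsto\theta+g(\theta)$ is properly homotopic to the identity of $\mathbb R$. By (D2), $H_c^*(W_A)$ is therefore concentrated in degree two, and it is the image under the connecting map of
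$$Q_A=\ker\bigl(H_c^1(Z_A)\to H_c^1(\mathbb R)\bigr).$$
Now $Z_A\subset A^\varepsilon\subset Z_{A^{2\varepsilon}}$, and $H_c^1(A^\varepsilon)\to H_c^1(\mathbb R)$ is an isomorphism. So $Q_A$ maps to zero in $H_c^1(Z_{A^{2\varepsilon}})$. Naturality finishes the proof. ∎

## 4. The invariant

A *frame* for a knot $K$ is a pair $(N,\phi)$, where $N$ is a region containing $K$ in its interior and $\phi:N\to\mathbb T$ has degree one on $K$. Frames exist because $K^{-1}:K\to\mathbb T$ extends over a neighbourhood of $K$. A frame for $K$ is also a frame for all knots sufficiently close to $K$.

Equip $N-K$ with the map $\phi$ and the class $w=\operatorname{lk}(\,\cdot\,,K)\bmod2$. Define
$$\nu_{N,\phi}(K;s)=\dim_{\mathbb Q_2}H_b^1(N-K;s)\in\{0,1,2,\dots,\infty\}.$$

**Proposition 4.1.** *If $(N,\phi)$ is a frame for every knot $K_u$ of an isotopy, then for each $s$ the number $\nu_{N,\phi}(K_u;s)$ is independent of $u$.*

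*Proof.* Fix $s$ and a time $u_0$. It suffices to prove constancy near $u_0$.

The map $\phi-K_{u_0}^{-1}:K_{u_0}\to\mathbb T$ has degree zero, so it lifts to a real function. Extend that function over $N$ by Tietze's theorem and subtract it from $\phi$. By Lemma 2.1(a), this changes none of the numbers in question. So we may assume that $\phi K_{u_0}$ is the identity.

Choose $0<\varepsilon<1/2$ with $12\varepsilon v(s)<1$. All $K_u$ with $u$ in some neighbourhood of $u_0$ are $\varepsilon$-straight. For any interval $[a,b]$ in this neighbourhood, Lemmas 3.1 and 2.2 give
$$H_b^1(N-K_a;s)\cong H_b^1(Y;s)\cong H_b^1(N-K_b;s).\qquad∎$$

Call two functions $\nu,\nu':\mathbb Q_2^\times\to\{0,1,\dots,\infty\}$ *equivalent* if there is a finite constant $C$ such that $\nu\le\nu'+C$ and $\nu'\le\nu+C$.

**Proposition 4.2.** *The equivalence class of the function $s\mapsto\nu_{N,\phi}(K;s)$ does not depend on the frame.*

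*Proof.* First let $N'\subset\operatorname{int}N$ be a smaller region with $K\subset\operatorname{int}N'$, and restrict $\phi$ to it. Put $E=N-\operatorname{int}N'$ and $\Sigma=\partial N'$. Thicken $E$ and $N'-K$ along a bicollar of $\Sigma$. Lemma 2.1 gives an exact sequence
$$H^0(\Sigma;s)\to H_b^1(N-K;s)\to H^1(E;s)\oplus H_b^1(N'-K;s)\to H^1(\Sigma;s).\tag{2}$$
Since $E$ and $\Sigma$ are compact polyhedra, their terms have dimensions bounded independently of $s$. So $N$ and $N'$ give equivalent functions.

Now let $(N_1,\phi_1)$ and $(N_2,\phi_2)$ be any two frames. The restriction of $\phi_1-\phi_2$ to $K$ lifts to a real function. Extend it to $g:S^3\to\mathbb R$. The circle-valued map $\phi_1-\phi_2-g$ vanishes on $K$, so it has a real lift near $K$.

Thus $\phi_1$ and $\phi_2$ differ by a real function on some region $N'$ with $K\subset\operatorname{int}N'$ and $N'\subset\operatorname{int}N_1\cap\operatorname{int}N_2$. Apply Lemma 2.1(a) and the first paragraph. ∎

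Write $[\nu_K]$ for this equivalence class.

**Theorem 4.3.** *The class $[\nu_K]$ is an isotopy invariant of $K$.*

*Proof.* Let $K_u$ be an isotopy. A frame for $K_{u_0}$ is a frame for all $K_u$ with $u$ in some interval about $u_0$. This interval does not depend on $s$. By Proposition 4.1, the entire function $\nu_{N,\phi}(K_u;\cdot)$ is constant on it. By Proposition 4.2, $[\nu_{K_u}]$ is therefore a well-defined, locally constant function of $u$. Hence it is constant. ∎

Say that a solid torus $V$ *carries* $K$ if $K\subset\operatorname{int}V$ and $K$ generates $H_1(V;\mathbb Z)$. Any two maps $V\to\mathbb T$ of degree one on $K$ then differ by a real function. So we may write $\nu_V$ without specifying $\phi$.

**Lemma 4.4.** *Suppose that $V$ carries $K$.*

(a) *If $(N,\phi)$ is a frame with $V\subset\operatorname{int}N$, then*
$$\nu_{N,\phi}(K;s)=\dim H^1(N-\operatorname{int}V;s)+\nu_V(K;s).$$

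(b) *If $K$ is $\varepsilon$-straight with respect to $\pi e^{-1}$ for some parametrization $e:\mathbb V\to V$, and $12\varepsilon v(s)<1$, then $\nu_V(K;s)=0$.*

*Proof.* The meridian of $V$ has monodromy $-1$. A torus with a nontrivial rank-one local system over a field is acyclic, so $H^*(\partial V;s)=0$. Part (a) now follows from (2). In (b), Lemmas 3.2 and 2.2 give $H_b^1(V-K;s)\cong H^1(\partial V;s)=0$. ∎

The core of a solid torus is $\varepsilon$-straight for every $\varepsilon$. Hence $[\nu_K]=[0]$ for every tame knot. Theorem 4.3 gives the following obstruction.

**Corollary 4.5.** *If $K$ is isotopic to the unknot, then $\sup_s\nu_{N,\phi}(K;s)<\infty$ for every frame $(N,\phi)$.*

## 5. The contribution of one layer

Let $E_k$ be the exterior of $P_k$ in $\mathbb V$. Let $\ell=\mathbb T\times\{x_0\}\subset\partial\mathbb V$ be the longitude lying above the diagram.

For type I put $\lambda=2$. For type II let $\lambda\in\mathbb Q_2$ be a root of
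$$2\lambda^2-3\lambda+2=0.$$
Such a root exists because the discriminant $-7\equiv1\pmod8$ is a square in $\mathbb Q_2$. In both cases $|\lambda+\lambda^{-1}|_2=2$. So $|\lambda|_2\ne1$, and $1,\lambda^k,\lambda^{-k}$ are distinct for all $k\ge1$.

**Lemma 5.1.** *Let $\chi:\pi_1E_k\to\mathbb Q_2^\times$ send the meridian of $P_k$ to $-1$ and $\ell$ to $r\ne1$. Then*
$$\dim H^1(E_k;\chi)=\begin{cases}1&\text{if }r=\lambda^{\pm k},\\0&\text{otherwise.}\end{cases}$$

*Proof.* One-cocycles correspond to affine actions of $\pi_1E_k$ on $\mathbb Q_2$ with linear part $\chi$. Two are cohomologous exactly when the actions are conjugate by a translation. Since $r\ne1$, each class has a unique representative in which $\ell$ acts by $z\mapsto rz$.

We have $\pi_1E_k=G\rtimes\langle\ell\rangle$, where $G$ is the group of the complement of the bi-infinite chain of stitches in $\mathbb R\times D^2$. The group $G$ has its Wirtinger presentation, and conjugation by $\ell$ shifts the generators by $k$ stitches.

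Each generator acts by a reflection $z\mapsto2x-z$. Call $x$ the *colour* of the corresponding arc. The Wirtinger relations become Fox's colouring rule: at each crossing, the colours of the two under-arcs add up to twice the colour of the over-arc. Thus $H^1(E_k;\chi)$ is the space of colourings of the infinite chain that are multiplied by $r$ under the shift by $k$ stitches. The direction of the shift will not matter.

Let $(x_1,x_2,x_3)$ be the colours at the left of a stitch, and let $(y_1,y_2,y_3)$ be the colours just after its clasp. The relations are
$$y_1+y_2=2x_1,\qquad x_1+x_2=2y_2,\qquad y_3=x_3.$$
The colours at the right of the stitch are $(y_1,\;y_3,\;2y_3-y_2)$ for type I, and $(y_1,\;2y_2-y_3,\;y_2)$ for type II. So passing through a stitch multiplies the colour vector by
$$M_{\rm I}=\begin{pmatrix}\frac32&-\frac12&0\\0&0&1\\-\frac12&-\frac12&2\end{pmatrix}
\qquad\text{or}\qquad
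M_{\rm II}=\begin{pmatrix}\frac32&-\frac12&0\\1&1&-1\\\frac12&\frac12&0\end{pmatrix}.$$

Both matrices fix $(1,1,1)$ and have determinant one. Their traces are $7/2$ and $5/2$. In each case the eigenvalues are therefore $1,\lambda,\lambda^{-1}$.

Since the matrix $M$ is invertible, every colour vector extends uniquely to a colouring of the infinite chain. The shift acts as $M^{\pm k}$, whose eigenvalues $1,\lambda^k,\lambda^{-k}$ are simple. ∎

**Proof of the first assertion of Theorem A.** Let $K=\bigcap V_i$ be a Bing sling. Each inclusion $V_i\subset V_{i-1}$ is a homotopy equivalence. By continuity of Čech cohomology, each restriction $H^1(V_i;\mathbb Z)\to H^1(K;\mathbb Z)$ is an isomorphism. So every $V_i$ carries $K$.

Put $L_i=V_{i-1}-\operatorname{int}V_i$. Applying Lemma 4.4(a) repeatedly gives
$$\nu_{V_0}(K;s)\ge\sum_{i\ge1}\dim H^1(L_i;s).$$

Identify $L_i$ with $E_{k_i}$. The character $\chi_s$ sends the meridian of the pattern to $-1$. It sends $\ell$ to $\pm s^{\pm1}$, where the two signs depend on the framing and orientation but not on $s$. By Lemma 5.1, $H^1(L_i;s)\neq0$ for one of the two values $s=\pm\lambda^{k_i}$.

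There are two types of stitch. So every layer with stitch number $k$ contributes at one of four values of $s$ that depend only on $k$. It follows that
$$\sup_s\nu_{V_0}(K;s)\ge\tfrac14\sup_k\#\{i:k_i=k\}.$$
If the right side is infinite, Corollary 4.5 shows that $K$ is not isotopic to the unknot. ∎

## 6. Construction of the examples

We must check that stitch numbers can be repeated many times while the intersection of the tori remains a simple closed curve. From now on all stitches have type I.

Regard $\mathbb V$ as a standard solid torus in $\mathbb R^3\subset S^3$. Call a smooth embedding $e:\mathbb V\to S^3$ *untwisted* if $e(\ell)$ has linking number zero with the core $e(\mathbb T\times\{0\})$. Untwisted embeddings preserve linking numbers up to an overall sign. So composites of untwisted embeddings are untwisted.

Fix an untwisted embedding $j:\mathbb V\to\operatorname{int}\mathbb V$ onto a tubular neighbourhood of $P_1$, of degree one in the circle direction. Write its $m$-th iterate as
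$$j^m(\theta,x)=\bigl(\theta+g_m(\theta,x),\;y_m(\theta,x)\bigr),$$
where $g_m:\mathbb V\to\mathbb R$ and $y_m:\mathbb V\to D^2$ are smooth. The lift of $j$ to the $k$-fold cyclic cover is
$$j_k(\theta,x)=\bigl(\theta+\tfrac1kg_1(k\theta,x),\;y_1(k\theta,x)\bigr).$$
This is an embedding onto a tubular neighbourhood of $P_k$. It is untwisted, because the signed crossing count that computes the relevant linking number is multiplied by $k$.

Let $\rho_k(\theta,x)=(\theta,x/k)$, and define the untwisted embedding $b_{k,m}=\rho_k\circ(j_k)^m$. Explicitly,
$$b_{k,m}(\theta,x)=\bigl(\theta+\tfrac1kg_m(k\theta,x),\;\tfrac1ky_m(k\theta,x)\bigr).\tag{3}$$
For fixed $m$ and $k\to\infty$, formula (3) shows that $b_{k,m}$ is within $O(1/k)$ of the map $(\theta,x)\mapsto(\theta,0)$, and that its first derivatives stay bounded.

**Lemma 6.1.** *Let $e$ be untwisted, and suppose that $V'=e\,b_{k,m}(\mathbb V)$ carries $K$. Put $V=e(\mathbb V)$. For $s\ne1$,*
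$$\nu_V(K;s)=\nu_{V'}(K;s)+\begin{cases}m&\text{if }s=2^{\pm k},\\0&\text{otherwise.}\end{cases}$$

*Proof.* Consider the nested solid tori
$$V\supset e\rho_kj_k(\mathbb V)\supset e\rho_k(j_k)^2(\mathbb V)\supset\dots\supset e\rho_k(j_k)^m(\mathbb V)=V'.$$
Each of the $m$ layers is a copy of $E_k$. For the first layer, note that $\rho_kj_k(\mathbb V)$ and $j_k(\mathbb V)$ are ambient isotopic in $\mathbb V$ relative to its boundary.

All the parametrizations are untwisted. So in each layer $\ell$ has linking number zero with $K$, and $\chi_s(\ell)=s^{\pm1}$. Apply Lemmas 4.4(a) and 5.1. ∎

**Proof of Theorem B and of existence in Theorem A.** We choose one sequence of integers $a_1<a_2<\cdots$ that will serve for all sequences $\mathbf m=(m_n)$ with $1\le m_n\le n$. Let $e_0$ be the standard inclusion of $\mathbb V$, and put
$$e_n=e_{n-1}\circ b_{a_n,m_n},\qquad c_n(\theta)=e_n(\theta,0).$$

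Choose $a_n$ so large that the following hold for each of the finitely many choices of $m_1,\dots,m_n$.

1. The map $b_{a_n,m_n}$ changes the circle coordinate by less than $2^{-n}$.
2. For all $(\theta,x)$, we have $|e_n(\theta,x)-c_{n-1}(\theta)|<2^{-n}$.
3. The Hölder norm of $c_n-c_{n-1}$ with exponent $n/(n+1)$ is less than $2^{-n}$.

This is possible by (3). For the third condition, $c_n-c_{n-1}$ has supremum norm $O(1/a_n)$ and bounded Lipschitz constant as $a_n\to\infty$. Its $C^\alpha$ norm is therefore $O(a_n^{\alpha-1})$.

The curves $c_n$ converge in $C^\alpha$ for every $\alpha<1$. Call the limit $B_{\mathbf m}$. The solid tori $e_n(\mathbb V)$ are nested, each in the interior of the preceding one. By condition 2, their intersection is the image of $B_{\mathbf m}$.

Summing condition 1 over $n>p$ and passing to the limit gives
$$\operatorname{dist}_{\mathbb T}\bigl(\pi e_p^{-1}B_{\mathbf m}(\theta),\,\theta\bigr)\le2^{-p}\qquad\text{for all }p\text{ and }\theta.\tag{4}$$
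If $B_{\mathbf m}(\theta)=B_{\mathbf m}(\theta')$, then (4) gives $\operatorname{dist}(\theta,\theta')\le2^{1-p}$ for every $p$. So $B_{\mathbf m}$ is injective.

Thus $B_{\mathbf m}$ is a Bing sling in which the stitch number $a_n$ occurs exactly $m_n$ times. Taking $m_n=n$ completes the proof of Theorem A.

Now fix $n$ and let $s=2^{\pm a_n}$. For all sufficiently large $p$, (4) and Lemma 4.4(b) give $\nu_{e_p(\mathbb V)}(B_{\mathbf m};s)=0$. Take such a $p\ge n$ and apply Lemma 6.1 to the first $p$ blocks. We obtain
$$\nu_{\mathbb V}(B_{\mathbf m};2^{\pm a_n})=m_n.\tag{5}$$

By Theorem 4.3, if $B_{\mathbf m}$ and $B_{\mathbf m'}$ are isotopic, then $\sup_n|m_n-m_n'|<\infty$. Reversing the orientation of a knot replaces $\phi$ by $-\phi$, and hence $s$ by $s^{-1}$. By the symmetry in (5), the same conclusion holds if orientations are ignored.

The sequences $m_n=\lceil\beta n\rceil$, for $0<\beta\le1$, therefore give continuum many pairwise non-isotopic knots. ∎

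## 7. Generic knots

**Proof of Theorem C.** The space $\mathcal K$ is a $G_\delta$ subset of $C(\mathbb T,S^3)$, so it is Polish. Smooth knots are dense in it by general position.

For a pair $(N,\phi)$, let $\Omega\subset\mathcal K$ be the open set of knots for which it is a frame. Countably many such sets cover $\mathcal K$. So it suffices to fix $(N,\phi)$ and $K_0\in\Omega$, and to show that the knots in $\Omega$ isotopic to $K_0$ form a meagre set.

Write $\nu=\nu_{N,\phi}$. By Theorem 4.3, these knots lie in the union over $d\in\mathbb N$ of the sets
$$F_d=\{K\in\Omega:\ \nu(K;s)\le\nu(K_0;s)+d\ \text{ and }\ \nu(K_0;s)\le\nu(K;s)+d\ \text{ for all }s\}.$$
We show that each $F_d$ is nowhere dense. Suppose instead that $F_d$ is dense in a nonempty open set $\Omega'\subset\Omega$.

Let $c\in\Omega'$ be a smooth knot. Choose an untwisted embedding $e:\mathbb V\to\operatorname{int}N$ with $e(\theta,0)=c(\theta)$. For fixed $s$, Lemma 4.4 gives
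$$\nu(K;s)=\dim H^1\bigl(N-\operatorname{int}e(\mathbb V);s\bigr)$$
for all $K$ sufficiently close to $c$. The right side is finite. It does not depend on $K$, since these knots are homologous in $e(\mathbb V)$ and so define the same class $w$ outside it.

Thus, for each $s$, the function $\nu(\,\cdot\,;s)$ is constant near $c$. Since $F_d$ is dense in $\Omega'$, it follows that $c\in F_d$. Consequently the functions $\nu$ of any two smooth knots in $\Omega'$ are finite and differ by at most $2d$.

Now put $m=2d+1$ and $c'(\theta)=e\,b_{k,m}(\theta,0)$. By (3), the smooth knot $c'$ lies in $\Omega'$ when $k$ is large. Lemmas 4.4 and 6.1 give
$$\nu(c';2^k)=\nu(c;2^k)+2d+1,$$
a contradiction. ∎
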